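\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dist}{dist}

\title{Carleson's theorem fails on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C15, 58J50, 42B20}

\begin{document}

\begin{abstract}
We prove that on every closed hyperbolic manifold of dimension $n\ge3$ there is a continuous function whose expansion in Laplace eigenfunctions diverges almost everywhere. On closed hyperbolic surfaces, we prove that the maximal partial sum operator is unbounded on $L^2$. Thus Carleson's theorem on Fourier series does not extend to eigenfunction expansions.
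\end{abstract}

\maketitle

\section{Introduction}

This paper concerns extensions of Carleson's theorem to operators with curved singularities. Pierce and Yung \cite{PY}, Becker \cite{Be} and Hsu and Lie \cite{HL} obtained positive results for kernels that are singular along a paraboloid. We consider multipliers that are singular along a curved hypersurface, as they arise in the summation of eigenfunction expansions, and show that for them Carleson's theorem can fail.

Let $M$ be a closed connected Riemannian manifold. Denote by $S_R$ the orthogonal projection in $L^2(M)$ onto the span of the eigenfunctions of $-\Delta$ with eigenvalue at most $R$, and put
$$
S^*f=\sup_R|S_Rf|\,.
$$
We call $M$ hyperbolic if it has constant curvature $-1$.

\begin{theorem}\label{thm main}
Let $M$ be a closed hyperbolic manifold of dimension $n\ge3$. Then there exists $f\in C(M)$ such that
$$
\limsup_{R\to\infty}|S_Rf(z)|=\infty\qquad\text{for almost every }z\in M\,.
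$$
The functions with this property form a residual subset of $C(M)$.
\end{theorem}

\begin{theorem}\label{thm surface}
Let $M$ be a closed hyperbolic surface. Then $S^*$ is not bounded on $L^2(M)$.
\end{theorem}

Note that $S_R$ involves no choice or rearrangement of a basis. Theorem \ref{thm main} rules out almost everywhere convergence in every space $L^p(M)$, including $L^2$ and $L^\infty$.

\subsection{Motivation}
On the circle, $S_Rf$ are the partial sums of the Fourier series of $f$. Carleson \cite{Ca} proved that they converge almost everywhere for $f\in L^2$, and Hunt \cite{Hu} proved that $S^*$ is bounded on $L^p$ for $1<p<\infty$. Whether spectral sums of $L^2$ functions converge almost everywhere in higher dimensions is a classical problem, see the survey \cite{AIN}. On flat tori it is the problem of spherical summation of multiple Fourier series. We know of no earlier result that decides it on a closed locally homogeneous manifold of dimension at least two.

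The operators in \cite{PY,Be,HL} combine maximal modulations with curvature. For instance, \cite{Be} bounds singular integrals along the paraboloid that are maximally modulated in the vertical direction. The operator $S^*$ has the same two features. Near a geodesic it is modelled by the maximal vertical modulation of a multiplier with a jump along a paraboloid.

\subsection{Dispersion along geodesics}
A high frequency wave that travels along a geodesic evolves in the transversal variables according to a Schr\"odinger equation. In flat space, the transversal frequency $\xi$ starts to disperse at time $|\xi|^{-2}$. In hyperbolic space it does so at time $\log(1/|\xi|)$. Widely separated frequency scales therefore become active one after the other, at equally spaced times. A spectral window of width $1/T$ averages over a geodesic segment of length $T$, and so gives equal weight to all of these scales. This allows a single transversal variable to imitate arbitrarily many, and it is the reason why our construction needs negative curvature.

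\subsection{Previous results}
By the Rademacher--Menshov theorem and Weyl's law, $S_Rf\to f$ almost everywhere on any closed manifold if $\log(2-\Delta)f\in L^2$, see also \cite{Me,CS}. On noncompact symmetric spaces of rank one, Meaney and Prestini \cite{MP} proved convergence for radial $L^2$ functions.

Known negative results for spectral sums concern exponents $p\ne2$. Fefferman's theorem on the ball multiplier \cite{Fe2} and the transplantation argument of Kenig, Stanton and Tomas \cite{KST} show that norm convergence fails for these exponents. Pointwise divergence for $p<2$ is discussed in \cite{AIN,CFZ}. In $L^2$, Fourier series may diverge if they are summed over a family of sets that is not nested. This was shown by Fefferman \cite{Fe1} for rectangles and by Karagulyan \cite{Ka} for balls with variable centers.

\subsection{Overview of the proof of Theorem \ref{thm main}}
We construct approximate eigenfunctions with distinct eigenvalues whose partial sums are large. They are supported near a geodesic segment, as in the theory of Gaussian beams \cite{Ra,EN}. The reduction to a Schr\"odinger equation is carried out in Section \ref{sec reduction}, and the main steps are stated in Section \ref{sec outline}.

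\subsubsection{The finite model: Bushes of lines}
In Section \ref{sec finite} we construct a counterexample on $\F_q^D$, with $D$ very large, for partial sums defined by quadratic polynomials in the frequency. The construction is inductive, and each step adds a time variable. For half of the times, the new function is a copy of the old one. For the other half it nearly vanishes, but its spectral pieces do not, and they have disjoint supports. There the partial sums pick up the energy of the function one more time. The passage from overlapping to disjoint tubes goes back to Fefferman \cite{Fe2}, and giving each direction its own radius is an idea of Tao \cite{Ta}.

\subsubsection{Simulation: Combs and chains}
In Section \ref{sec simulation} we reproduce the finite model with solutions of the one dimensional Schr\"odinger equation. We borrow two ideas from quantum information theory: encoding a finite group by periodic combs \cite{GKP}, and passing a state along a chain by successive measurements \cite{RB}. The section is self-contained.

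\subsubsection{Amplitudes: A Cantor set of beams}
The waves obtained in this way grow exponentially along the geodesic. This is harmless for Theorem \ref{thm surface}, but for divergence we need them to have roughly constant size. In Sections \ref{sec amplitudes} and \ref{sec quasimodes} we cancel the growth by dispersion in the remaining $n-2$ variables.

\medskip
In Section \ref{sec divergence} we cover the manifold with randomly placed copies of the construction, following Stein \cite{St}.

\subsection{Limitations and further questions}
Our argument does not apply to flat tori or round spheres, and we do not settle the problem there. For hyperbolic surfaces we do not know whether $S^*$ is of weak type $(2,2)$, because no variable is left in which to correct the amplitude. We use constant curvature to separate the transversal variables. It would be interesting to know whether Theorem \ref{thm main} holds in variable negative curvature.

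\section{Reduction to a Schr\"odinger operator}\label{sec reduction}

We write $e(t)=e^{2\pi it}$, $e_q(t)=e(t/q)$ and $\T=\R/\Z$. The letters $c,C$ denote positive constants that depend only on $M$ and may change from line to line. Constants $C'$ may depend on all parameters chosen so far.

We use coordinates $(x,t)\in\R^{n-1}\times\R$ on $\Hy^n$ in which the metric is $e^{-2t}|dx|^2+dt^2$. Then
$$
dV=e^{-(n-1)t}\,dx\,dt\,,\qquad \Delta=\partial_t^2-(n-1)\partial_t+e^{2t}\Delta_x\,.
$$
We call the geodesic $\{x=0\}$ the axis. Define, in any number of $x$ variables,
$$
P=-2i\partial_t-\tfrac2\pi e^{2t}\Delta_x\,.
$$
The functions $e(x\cdot\xi-e^{2t}|\xi|^2)$ solve $Pw=0$, and products of solutions in separate $x$ variables are solutions. For $\lambda\ge1$ put
$$
\tilde w=e^{(n-1)t/2}w\,,\qquad \iota_\lambda w(x,t)=e^{i\lambda t}\,\tilde w\big((2\lambda/\pi)^{1/2}x,t\big)\,.
$$
A direct computation gives
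\begin{equation}\label{eq conj}
\Big(-\Delta-\frac{(n-1)^2}{4}-\lambda^2\Big)\iota_\lambda w=\iota_\lambda(\lambda Pw-\partial_t^2w)\,.
\end{equation}
We have $\|\tilde w\|_{L^2(V)}=\|w\|_{L^2(dx\,dt)}$. The distribution of $|\iota_\lambda w|$ with respect to $V$ is that of $|\tilde w|$, multiplied by $(2\lambda/\pi)^{-(n-1)/2}$. If $w$ has compact support, then the support of $\iota_\lambda w$ shrinks into a segment of the axis as $\lambda\to\infty$.

Write $M=\Gamma\backslash\Hy^n$, and let $G$ be the isometry group of $\Hy^n$. Each $g\in\Gamma\backslash G$ defines a Riemannian covering $\pi_g:\Hy^n\to M$ by $\pi_g(z)=\Gamma gz$. For compactly supported $h$ on $\Hy^n$ let
$$
h^g(z)=\sum_{\pi_g(z')=z}h(z')\,.
$$
The map $h\mapsto h^g$ commutes with $\Delta$. We equip $\Gamma\backslash G$ with its invariant probability measure.

\begin{lemma}\label{lem cover}
For every $z\in M$ and $h\ge0$ we have $\E\, h^g(z)=|M|^{-1}\int h\,dV$. If $n\ge3$, then $\pi_g$ is almost surely injective on the axis.
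\end{lemma}

\begin{proof}
Unfolding the sum over $\Gamma$ shows that $\E\, h^g(z)$ is a constant multiple of $\int h\,dV$, independent of $z$. Integration over $z$ determines the constant. If $\pi_g$ is not injective on the axis, then the image of the axis under $g$ passes through $z$ and $\gamma z$ for some $z\in\Hy^n$ and $\gamma\in\Gamma\setminus\{1\}$. Since $\gamma z\ne z$, such geodesics form a countable union of smooth images of $\Hy^n$. The space of geodesics has dimension $2n-2>n$, so they form a null set.
\end{proof}

\section{Outline of the construction}\label{sec outline}

Fix a large integer $J$ and put
$$
d=J^{10}\,,\qquad \mathbf L=\{-d,\dots,d\}^J\,,\qquad N=|\mathbf L|\,.
$$
We call the elements of $\mathbf L$ labels and order them lexicographically. For a vector $v$ indexed by a finite ordered set, define the norm
$$
\|v\|_*=\max_{I\text{ interval}}\Big|\sum_{\ell\in I}v_\ell\Big|\,.
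$$
For a function $F$ and $\eta>0$ let
$$
\ex_\eta(F)=\|(|F|-\eta)_+\|_2\,.
$$
This is the $L^2$ distance from $F$ to the set of functions bounded by $\eta$. It is attained by the truncation $F\min\{1,\eta/|F|\}$.

On $\F_q^D$ we use the uniform probability measure, and we write $f(y)=\sum_k\hat f(k)e_q(k\cdot y)$.

\begin{proposition}\label{prop finite}
Let $0<\eta\le1$ and let $q>2d$ be prime. There exist $D\ge1$, a polynomial map $Q:\F_q^D\to\F_q^J$ of degree at most two, and a nonzero function $f=\sum_{\ell\in\mathbf L}f_\ell$ on $\F_q^D$ with $\hat f_\ell$ supported in $\{Q=\ell\}$, such that
$$
|\{\|(f_\ell)\|_*\ge1/4\}|\ge c\sqrt J\,\|f\|_2^2\,,\qquad \ex_\eta(f)^2\le CJ^{-9}\|f\|_2^2\,.
$$
\end{proposition}

The next proposition says that solutions of $Pw=0$ can reproduce the functions $f_\ell$ during the time intervals
$$
I_s=[(s+5/8)\Lambda,(s+7/8)\Lambda]\,,\qquad s=0,1,2,\dots\,,
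$$
with phases that we may prescribe separately on each interval.

\begin{proposition}\label{prop simulation}
Let $q,D,Q,f_\ell$ be as in Proposition \ref{prop finite}. Let $0<\varepsilon<1$, $L\ge1$ and $\sigma_0,\dots,\sigma_{L-1}\in\F_q^J$ with $\sigma_0=0$. There exist $0<p_0\le\dots\le p_{L-1}$ such that the following holds for arbitrarily large $\Lambda$. There are $\xi\in\R^{DL}$ with rationally independent entries and functions
$$
u_\ell(\theta,t)=\sum_{r\in\Z^{DL}}c_\ell(r)\,e\big(r\cdot\theta-e^{2t}(r\cdot\xi)^2\big)\,,\qquad\theta\in\T^{DL}\,,
$$
where the $c_\ell$ have finite, pairwise disjoint supports and $\|c_\ell\|_{\ell^2}=\|f_\ell\|_2$. For each $s<L$ and each $t\in I_s$ outside a set of measure $\varepsilon|I_s|$, there are a set $\Omega\subset\T^{DL}$ of measure $p_s$, a unimodular function $\omega$, and a uniformly distributed map $y:\Omega\to\F_q^D$, such that for all $\ell$
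$$
\big\|u_\ell(\cdot,t)-p_s^{-1/2}\,\omega\mathbf 1_\Omega\, e_q(\sigma_s\cdot\ell)f_\ell(y)\big\|_{2}\le\varepsilon\|f\|_2\,.
$$
\end{proposition}

The third ingredient is a solution that is spread over a set of prescribed measure $\mu(t)$.

\begin{proposition}\label{prop amplitude}
Let $m=n-2\ge1$. Let $\mu:[0,T]\to(0,\infty)$ be Lipschitz with $0\le(\log\mu)'\le2m$ and $\mu(T)=e^{2mT}$. There is a smooth solution of $PW=0$ on $\R^m\times\R$, Schwartz in $x$, with $\|W(\cdot,t)\|_2=1$ and
$$
\frac1T\int_0^T\Big(\mu(t)^{-1/2}\|W(\cdot,t)\|_1+\mu(t)\|W(\cdot,t)\|_4^4\Big)\,dt\le C\,.
$$
\end{proposition}

We combine these to obtain approximate eigenfunctions of $P$. Put
$$
A_\ell=N^{-2}\sum_{j=1}^J\ell_j(3d)^{-j}\,,\qquad\ell\in\mathbf L\,.
$$
These numbers increase with $\ell$, satisfy $|A_\ell|\le N^{-2}$, and differ from each other by at least $N^{-4}/4$. Fix a nonzero smooth $1$-periodic function $0\le\beta\le1$ supported in $[5/8,7/8]+\Z$.

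\begin{proposition}\label{prop quasimodes}
There exist $\Lambda,\m>0$ and $w_\ell\in C_c^\infty(\R^{n-1}\times\R)$ such that, with $w=\beta(t/\Lambda)\sum_\ell w_\ell$,
\begin{equation}\label{eq quasi}
\|w\|_2^2\le C\m\,,\qquad\Big\|\Big(\frac{\Lambda}{4\pi}P-A_\ell\Big)w_\ell\Big\|_2\le CN^{-7}\m^{1/2}\,.
\end{equation}
If $n=2$, then in addition
\begin{equation}\label{eq strong}
\int\|(w_\ell)\|_*^2\,dx\,dt\ge c\sqrt J\,\m\,.
\end{equation}
If $n\ge3$, then in addition, with $\ex$ taken with respect to $V$,
\begin{equation}\label{eq weak}
V(\{\|(\tilde w_\ell)\|_*>c\})\ge c\sqrt J\,\m\,,\qquad\ex_{1/J}(\tilde w)^2\le CJ^{-9}\m\,.
\end{equation}
\end{proposition}

\section{The finite model: Proof of Proposition \ref{prop finite}}\label{sec finite}

\subsection{Bushes}
Let $H\subset\F_q$ be nonempty. For $b\in(\F_q^D)^H$ write $\Sigma b=\sum_hb_h$. Given $f$ on $\F_q^D$, define for $x,y\in(\F_q^D)^H$ and $t\in\F_q$
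$$
\mathcal B_Hf(x,y,t)=\sum_{b\in(\F_q^D)^H}\hat f(\Sigma b)\,e_q(b\cdot y)\prod_{h\in H}\mathbf 1[x_h=(t-h)b_h]\,.
$$

\begin{lemma}\label{lem bush}
There is a unimodular function $\omega$, independent of $f$, such that
$$
\mathcal B_Hf(x,y,t)=\omega(x,y,t)\cdot\begin{cases}\mathbf 1[x_t=0]\,f(y_t)&\text{if }t\in H\,,\\ \hat f\big(\sum_h(t-h)^{-1}x_h\big)&\text{if }t\notin H\,.\end{cases}
$$
In particular $\|\mathcal B_Hf(\cdot,\cdot,t)\|_2^2=q^{-D}\|f\|_2^2$ for all $t$. Moreover,
\begin{equation}\label{eq bush fourier}
\mathcal B_Hf=q^{-D|H|}\sum_{a,b}\hat f(\Sigma b)\,e_q\Big(\sum_hh\,a_h\cdot b_h\Big)\,e_q(a\cdot x+b\cdot y-t\,a\cdot b)\,.
\end{equation}
\end{lemma}

\begin{proof}
The indicator functions determine $b_h$ for every $h\ne t$. This gives the formula for $t\notin H$. If $t\in H$, then they force $x_t=0$ and leave $b_t$ free. Summing over $k=\Sigma b$ in place of $b_t$ gives the formula, because
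$$
b\cdot y=k\cdot y_t+\sum_{h\ne t}b_h\cdot(y_h-y_t)\,.
$$
For \eqref{eq bush fourier}, expand each indicator function into characters.
\end{proof}

\subsection{The induction}
Let $\phi$ be the Fej\'er mean of degree $d$ of $\mathbf 1_{[0,1/2]}$ on $\T$. Then $0\le\phi\le1$, $\hat\phi(0)=1/2$ and $|\hat\phi(\nu)|\le1/|\nu|$. Also $\phi$ differs from $\mathbf 1_{[0,1/2]}$ by at most $C/(1+d\dist(\cdot,\frac12\Z))$. We regard $\phi$ as the function $\phi(t/q)$ on $\F_q$, and we put
$$
H=\{0,\dots,(q-1)/2\}\,,\qquad Z=\F_q\setminus H\,.
$$
For large $J$ we then have $1/4\le\|\phi\|_2^2\le1/2$ and
\begin{equation}\label{eq phi}
\|\phi\mathbf 1_Z\|_2^2\le C/d\,,\qquad|\{t\in H:\phi(t)\ge1-1/J\}|\ge\tfrac12(1-1/J)\,.
\end{equation}

We construct, for $j=0,\dots,J$, a function $f=\sum f_\ell$ with $0<\|f\|_2\le1$ and a map $Q$ as in the proposition, but with labels $\ell\in\{-d,\dots,d\}^j$. We keep track of the quantities
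$$
r_j=\frac{|\{\|(f_\ell)\|_*\ge(1-1/J)^j\}|}{\|f\|_2^2}\,,\qquad s_j=\frac{\ex_\eta(f)^2}{\|f\|_2^2}\,,
$$
and of the variance $v_j$ of $\log|\hat f(k)|$ when $k$ is chosen with probability $|\hat f(k)|^2/\|f\|_2^2$. For $j=0$ we take the constant function $\eta$, so that $s_0=v_0=0$. We will show that
\begin{equation}\label{eq recursion}
v_{j+1}\le v_j+C\,,\qquad s_{j+1}\le s_j+\frac Cd\,,\qquad r_{j+1}\ge\Big(1-\frac1J\Big)r_j+\frac c{\sqrt{j+1}}\,.
\end{equation}
Since $(1-1/J)^J\ge1/4$, this proves the proposition.

Suppose that $f$ and $Q$ have been constructed at step $j$, with $v_j\le Cj$. By Chebyshev's inequality and pigeonholing, there is $0<\varrho\le1$ such that the frequencies with $\varrho\le|\hat f(k)|<2\varrho$ carry a proportion at least $c(j+1)^{-1/2}$ of $\|f\|_2^2$. Hence
\begin{equation}\label{eq popular}
\#\{k:|\hat f(k)|\ge\varrho\}\ge c(j+1)^{-1/2}\varrho^{-2}\|f\|_2^2\,.
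\end{equation}
Let $K=\lceil16\varrho^{-2}\rceil$ and $g(y)=\sum_{i=1}^Ke_q(y_i)$ on $\F_q^K$. We have $\|g\|_2^2=K$ and $\|g\|_4^4\le2K^2$. By the Paley--Zygmund inequality, $|g|\ge\sqrt K/2$ on a set of measure at least $1/4$. For $|\nu|\le d$ define
$$
F_{\ell,\nu}(x,y,x',y',t)=\hat\phi(\nu)e_q(\nu t)\,\mathcal B_Hf_\ell(x,y,t)\,\mathcal B_Zg(x',y',t)\,.
$$
The function at step $j+1$ is the sum $F=\phi\cdot\mathcal B_Hf\cdot\mathcal B_Zg$ of these pieces. With $\kappa=Kq^{-D-K}\le1$, Lemma \ref{lem bush} gives
$$
\|F\|_2^2=\kappa\|\phi\|_2^2\|f\|_2^2\,.
$$

Let $(a,b,a',b',\tau)$ be the frequencies dual to $(x,y,x',y',t)$. By \eqref{eq bush fourier}, the spectrum of $F_{\ell,\nu}$ lies in the set where
$$
Q(\Sigma b)=\ell\,,\qquad\tau+a\cdot b+a'\cdot b'=\nu\,.
$$
The left hand sides define the new map of degree at most two. The Fourier coefficients of $F$ have modulus proportional to $|\hat f(\Sigma b)||\hat g(\Sigma b')||\hat\phi(\nu)|$. Under the weight $|\hat F|^2$, the variables $\Sigma b$ and $\nu$ are independent, and $|\hat g(\Sigma b')|=1$. Therefore
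$$
v_{j+1}\le v_j+4\sum_\nu|\hat\phi(\nu)|^2\log^2|\hat\phi(\nu)|\le v_j+C\,.
$$

Fix $t\in H$. By Lemma \ref{lem bush} there is a set of $(x,x')$ of measure $\kappa$ on which
$$
\sum_\nu F_{\ell,\nu}=\omega\,\phi(t)f_\ell(y_t)\,,
$$
with $\omega$ unimodular and independent of $\ell$. Outside this set the sum vanishes. Since $(\phi|f|-\eta)_+\le\phi(|f|-\eta)_+$, the times in $H$ contribute at most $s_j$ to $s_{j+1}$. By \eqref{eq phi} the times in $Z$ contribute at most $C/d$. Next, if $I$ is an interval of old labels, then $I\times\{-d,\dots,d\}$ is an interval of new labels. So by \eqref{eq phi} the times in $H$ contribute at least $(1-1/J)r_j$ to $r_{j+1}$.

Now fix $t\in Z$. The vector $k=\sum_{h\in H}(t-h)^{-1}x_h$ is uniformly distributed, and Lemma \ref{lem bush} gives
$$
\|(F_{\ell,\nu})\|_*\ge\max_\ell|F_{\ell,0}|=\tfrac12|\hat f(k)|\,\mathbf 1[x'_t=0]\,|g(y'_t)|\,.
$$
This is at least $1$ if $|\hat f(k)|\ge\varrho$, $x_t'=0$ and $|g(y_t')|\ge\sqrt K/2$. By \eqref{eq popular}, these three independent events hold together on a set of measure at least
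$$
c(j+1)^{-1/2}\varrho^{-2}\|f\|_2^2\,q^{-D-K}\ge c(j+1)^{-1/2}\kappa\|f\|_2^2\,.
$$
Thus the times in $Z$ contribute at least $c(j+1)^{-1/2}$ to $r_{j+1}$, and \eqref{eq recursion} follows. \qed

\section{Simulation: Proof of Proposition \ref{prop simulation}}\label{sec simulation}

\subsection{Combs}
We need narrow functions that have nearly constant modulus both in space and in frequency. Quadratic phases have this property, as was observed by Littlewood \cite{Li}.

\begin{lemma}\label{lem flat}
Let $0<\delta<1$ and $\varepsilon'>0$. There are a multiple $K$ of $q$ and functions $\kappa,\kappa^\flat$ on $\T^D$ with $\|\kappa-\kappa^\flat\|_2\le\varepsilon'$ and
$$
|\hat\kappa|=K^{-D/2}\mathbf 1_{\{0,\dots,K-1\}^D}\,,\qquad|\kappa^\flat|=\delta^{-D/2}\mathbf 1_{[0,\delta]^D}\,.
$$
\end{lemma}

\begin{proof}
By taking tensor products we may assume $D=1$. Let $\kappa^\flat(\theta)=\delta^{-1/2}\mathbf 1_{[0,\delta]}(\theta)\,e(K\theta^2/(2\delta))$. Completing the square gives, with $a=r/K$,
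$$
K^{1/2}|\widehat{\kappa^\flat}(r)|=\Big|\int_{-a\sqrt{K\delta}}^{(1-a)\sqrt{K\delta}}e(s^2/2)\,ds\Big|\,.
$$
As $K\to\infty$ this tends to $1$, uniformly for $a$ in compact subsets of $(0,1)$. For $0\le r<K$ let $\hat\kappa(r)$ have modulus $K^{-1/2}$ and the same argument as $\widehat{\kappa^\flat}(r)$. Then $\kappa$ and $\kappa^\flat$ are unit vectors whose inner product tends to $1$.
\end{proof}

We choose $\kappa_i,\kappa_i^\flat,K_i$ for $i=1,\dots,L$ successively by Lemma \ref{lem flat}, with
\begin{equation}\label{eq widths}
\varepsilon'=\frac{\varepsilon}{2Lq^{2DL}}\,,\qquad\delta_i=c\,\varepsilon q^{-1}(K_1\cdots K_{i-1})^{-2D}\,,
\end{equation}
where $c<1$ is a small constant.

\subsection{Chains}
Let $\Psi_i=(\sigma_i-\sigma_{i-1})\cdot Q$ for $1\le i<L$. For $k=(k_1,\dots,k_L)\in(\F_q^D)^L$ put $z_i=k_{i+1}+\dots+k_L$ and
$$
a_\ell(k)=\hat f_\ell(z_0)\prod_{i=1}^{L-1}e_q(\Psi_i(z_i))\,.
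$$
Consider the Gauss sums $\mathcal G_i(y)=\E_z\,e_q(\Psi_i(z)+z\cdot y)$. Expanding the square shows that $q^D|\mathcal G_i(y)|^2$ is the sum of a character over the radical of the quadratic part of $\Psi_i$. So $|\mathcal G_i|$ is constant on its support. If the support has $\gamma_i\le q^D$ points, then by Parseval's identity $|\mathcal G_i|^2=1/\gamma_i$ there.

Fix $0\le s<L$. We write a prime for the first $s$ blocks of a vector, and a double prime for the remaining ones. For $y''=(y_{s+1},\dots,y_L)$ define the partial Fourier transform
$$
b_\ell(k',y'')=\E_{k''}\,a_\ell(k',k'')\,e_q(k''\cdot y'')\,.
$$

\begin{lemma}\label{lem chain}
There are $v=v(k')\in\F_q^D$ and a unimodular $\omega=\omega(k',y'')$, both independent of $\ell$, such that
$$
b_\ell(k',y'')=q^{-D}\omega\,e_q(\sigma_s\cdot\ell)\,f_\ell(y_{s+1}+v)\prod_{s<i<L}\mathcal G_i(y_{i+1}-y_i)\,.
$$
\end{lemma}

\begin{proof}
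We use $z_s,\dots,z_{L-1}$ as variables in place of $k''$. Then
$$
k''\cdot y''=z_s\cdot y_{s+1}+\sum_{s<i<L}z_i\cdot(y_{i+1}-y_i)\,,
$$
and the averages over $z_i$ with $i>s$ give the Gauss sums. For $i\le s$ we have $z_i=z_0-k_1-\dots-k_i$. A translate of a quadratic polynomial differs from it by an affine function. Hence
$$
\sum_{i=1}^s\Psi_i(z_i)=\sigma_s\cdot Q(z_0)+v\cdot z_0+v_0\,,
$$
where $v$ and $v_0$ depend only on $k'$. Now average over $z_0$ in place of $z_s$, and use that $Q=\ell$ on the support of $\hat f_\ell$.
\end{proof}

\subsection{The waves}
Fix $\alpha\in\R^D$ with rationally independent entries, and let
$$
\xi=(e^{-\Lambda}\alpha,e^{-2\Lambda}\alpha,\dots,e^{-L\Lambda}\alpha)\,.
$$
The entries of $\xi$ are rationally independent for all but countably many $\Lambda$. For $r=(r_1,\dots,r_L)\in(\Z^D)^L$ define
$$
c_\ell(r)=q^{D/2}a_\ell(r\bmod q)\prod_{i=1}^L\hat\kappa_i(r_i)\,.
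$$
These sequences have finite, disjoint supports. Since $q$ divides every $K_i$, we have $\|c_\ell\|_{\ell^2}=\|f_\ell\|_2$. In the rest of the proof, $C'$ is independent of $\Lambda$.

Let $t\in I_s$. On the support of $c_\ell$ we have $e^{2t}(r''\cdot\xi'')^2\le C'e^{-\Lambda/4}$. So up to an error of norm at most $\varepsilon\|f\|_2/2$, if $\Lambda$ is large, we may drop this term from the phase $e^{2t}(r\cdot\xi)^2$. The mixed term is linear in $r''$. We insert $a_\ell(k',k'')=\sum_{y''}b_\ell(k',y'')e_q(-k''\cdot y'')$ and sum over $r''$. The result is
\begin{equation}\label{eq expansion}
q^{D/2}\sum_{r'}\sum_{y''}b_\ell(r',y'')\,e\big(r'\cdot\theta'-e^{2t}(r'\cdot\xi')^2\big)\prod_{i\le s}\hat\kappa_i(r_i)\prod_{i>s}\kappa_i\Big(\theta_i-\frac{y_i}q-h_i(r')\Big)\,,
\end{equation}
where
$$
h_i(r')=2e^{2t}(r'\cdot\xi')\,e^{-i\Lambda}\alpha\,.
$$
Next we replace $\kappa_i$ by $\kappa_i^\flat$ for $i>s$. Terms with different $r'$ are orthogonal in $\theta'$, and $|b_\ell|\le\|f\|_2$. So this changes \eqref{eq expansion} in $L^2$ by at most
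$$
q^{D/2+DL}L\varepsilon'\|f\|_2\le\varepsilon\|f\|_2/2\,.
$$

We claim that for most $t\in I_s$, the terms now have pairwise disjoint supports. For equal $r'$ and different $y''$ this holds because $\delta_i<1/q$. For $r'\ne\tilde r'$, consider the first coordinate of $\theta_{s+1}$. The supports can only meet if
\begin{equation}\label{eq collision}
\dist(Be^{2t},\Z)\le q\delta_{s+1}\,,\qquad B=2q\alpha_1e^{-(s+1)\Lambda}(r'-\tilde r')\cdot\xi'\,.
\end{equation}
For large $\Lambda$, the first block in which $r'$ and $\tilde r'$ differ dominates, so that $|(r'-\tilde r')\cdot\xi'|\ge e^{-s\Lambda}/C'$. Thus $|B|e^{2t}\ge e^{\Lambda/4}/C'\ge1$ on $I_s$. By the substitution $z=|B|e^{2t}$ on each unit interval, \eqref{eq collision} holds on a set of times of measure at most $Cq\delta_{s+1}|I_s|$. There are at most $(K_1\cdots K_s)^{2D}$ pairs $r',\tilde r'$. By \eqref{eq widths}, the claim holds outside a set of times of measure $\varepsilon|I_s|$.

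Fix a time at which the supports are disjoint. Each support has measure $\prod_{i>s}\delta_i^D$. Let $\Omega$ be the union of those on which the Gauss sums in Lemma \ref{lem chain} are nonzero. Its measure is
$$
p_s=q^D\prod_{i\le s}K_i^D\prod_{i>s}\delta_i^D\prod_{s<i<L}\gamma_i\,.
$$
On the support indexed by $(r',y'')$ put $y=y_{s+1}+v(r')$. This map is uniformly distributed on $\Omega$, since $y_{s+1}$ is unconstrained once $r'$ and the differences $y_{i+1}-y_i$ are fixed. By Lemma \ref{lem chain}, the modified sum \eqref{eq expansion} equals
$$
p_s^{-1/2}\,\omega\mathbf 1_\Omega\,e_q(\sigma_s\cdot\ell)f_\ell(y)\,,
$$
with $\omega$ unimodular and independent of $\ell$. The numbers $p_s$ do not depend on $\Lambda$, and
$$
p_{s+1}/p_s=K_{s+1}^D\delta_{s+1}^{-D}\gamma_{s+1}^{-1}\ge1\,.
$$
This completes the proof. \qed

\section{Amplitudes: Proof of Proposition \ref{prop amplitude}}\label{sec amplitudes}

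Put $\mathcal N(t)=\mu(t)e^{-2mt}$. Then $\mathcal N(T)=1$ and $-2m\le(\log\mathcal N)'\le0$. Define $t_i$ by $e^{2t_i}=2^i$, and let $i_0$ be the largest integer with $t_{i_0}\le T$. The integers
$$
k_i=\lfloor m^{-1}\log_2\mathcal N(t_i)\rfloor\,,\qquad0\le i\le i_0\,,
$$
satisfy $k_i-k_{i+1}\in\{0,1\}$ and $k_{i_0}=0$. Let
$$
Y=\Big\{\sum_{0\le i<i_0}(k_i-k_{i+1})2^iv_i:v_i\in\{0,1\}^m\Big\}\subset\Z^m\,.
$$
This set meets exactly $2^{mk_i}$ dyadic cubes of side $2^i$, and each of them contains the same number of its points. So for each $t\in[0,T]$, the set $Y$ is evenly distributed over a family $\mathcal Q_t$ of dyadic cubes of side comparable to $e^{2t}$, with $|\mathcal Q_t|$ comparable to $\mathcal N(t)$.

Fix $\psi_0\in C_c^\infty((0,1)^m)$ with $\|\psi_0\|_2=1$, and let
$$
\psi(x,t)=\int\hat\psi_0(\xi)\,e(x\cdot\xi-e^{2t}|\xi|^2)\,d\xi\,.
$$
The integer translates of $\psi(\cdot,t)$ are orthonormal. The explicit formula for the Schr\"odinger kernel gives, for $t\ge0$,
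$$
|\psi(x,t)|\le Ce^{-mt}(1+e^{-2t}|x|)^{-2m}\,.
$$
With independent random signs define
$$
W(x,t)=|Y|^{-1/2}\sum_{y\in Y}\pm\,\psi(x-y,t)\,.
$$
Then $PW=0$ and $\|W(\cdot,t)\|_2=1$. The function $h=\E|W(\cdot,t)|^2$ has integral $1$ and satisfies
$$
h(x)\le C\mu(t)^{-1}\sum_{Q\in\mathcal Q_t}(1+e^{-2t}\dist(x,Q))^{-4m}\,.
$$
Hence $h\le C/\mu(t)$ and $\int h^{1/2}\le C\mu(t)^{1/2}$. Since $\E|W|\le h^{1/2}$ and $\E|W|^4\le3h^2$, the required estimate holds in expectation. So it holds for some choice of signs. \qed

\section{Quasimodes: Proof of Proposition \ref{prop quasimodes}}\label{sec quasimodes}

Let $\eta=J^{-6}$, $\varepsilon=N^{-2}$ and $L=4N^7$, and choose a prime $q>N^3$. Let $f$ be given by Proposition \ref{prop finite}. Let the $j$-th entry of $\sigma_s$ be the residue of an integer nearest to $-qsN^{-2}(3d)^{-j}$. Then for $t\in I_s$
$$
|e(A_\ell t/\Lambda)e_q(\sigma_s\cdot\ell)-1|\le2\pi(|A_\ell|+Jd/q)\le C\varepsilon\,.
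$$
We apply Proposition \ref{prop simulation} with $\Lambda$ large, and put
$$
T=L\Lambda\,,\qquad U_\ell=e(A_\ell t/\Lambda)u_\ell\,,\qquad U=\sum_\ell U_\ell\,.
$$
By orthogonality, $\|U(\cdot,t)\|_2=\|f\|_2$ for all $t$.

Call $t$ regular if it lies in some $I_s$ with $s<L$, outside the exceptional set. For such $t$,
$$
\sum_\ell\big\|U_\ell(\cdot,t)-p_s^{-1/2}\omega\mathbf 1_\Omega f_\ell(y)\big\|_2\le CN^{-1}\|f\|_2\,.
$$
With Proposition \ref{prop finite} and Chebyshev's inequality we obtain
\begin{equation}\label{eq lower}
|\{\theta:p_s^{1/2}\|(U_\ell(\theta,t))\|_*>1/8\}|\ge c\,p_s\sqrt J\,\|f\|_2^2
\end{equation}
and
\begin{equation}\label{eq upper}
\ex_{\eta p_s^{-1/2}}(U(\cdot,t))\le CJ^{-9/2}\|f\|_2\,.
\end{equation}
The regular times in $[T/4,3T/4]$ have measure at least $(1-\varepsilon)T/8$.

\subsection{The case $n\ge3$}
Extend the values $p_s$ on $I_s$ to a continuous function $p$ on $[0,T]$, with $\log p$ linear between consecutive intervals $I_s$ and constant near the endpoints. The numbers $p_s$ increase and do not depend on $\Lambda$. So for large $\Lambda$ we have $0\le(\log p)'\le1$. Let
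$$
\mu(t)=\mu_0e^{(n-1)t}/p(t)\,,
$$
with $\mu_0$ chosen so that $\mu(T)=e^{2(n-2)T}$. Then $n-2\le(\log\mu)'\le n-1\le2(n-2)$, and Proposition \ref{prop amplitude} provides a solution $W$.

For all $t$ outside a set of measure $T/100$ we have $\|W\|_1\le C\mu^{1/2}$ and $\|W\|_4^4\le C/\mu$. By the first bound, at least half of $\|W\|_2^2$ comes from the set where $|W|>c\mu^{-1/2}$. By the second bound and Cauchy--Schwarz,
\begin{equation}\label{eq W lower}
|\{x':\mu(t)^{1/2}|W(x',t)|>c\}|\ge c\mu(t)\,.
\end{equation}

Fix $\zeta\in C_c^\infty((0,1))$ equal to $1$ on $[1/4,3/4]$, and $\chi\in C_c^\infty((-2,2)^{n-1})$ equal to $1$ on $[-1,1]^{n-1}$, both with values in $[0,1]$. For large $\rho$ and $x=(x_1,x')$ define
$$
w_\ell(x,t)=\mu_0^{1/2}\zeta(t/T)\chi(x/\rho)\,U_\ell(x_1\xi,t)\,W(x',t)\,,\qquad\m=\mu_0\rho T\|f\|_2^2\,.
$$
By the choice of $\mu$,
\begin{equation}\label{eq physical}
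\tilde w_\ell=\zeta(t/T)\chi(x/\rho)\cdot p^{1/2}U_\ell\cdot\mu^{1/2}W\,.
\end{equation}
The line $x_1\mapsto x_1\xi$ is equidistributed in $\T^{DL}$. As $\rho\to\infty$ we may therefore replace averages over $x_1$ by integrals over $\theta$. We do so for continuous functions and, in lower bounds, for open sets.

This gives $\|w\|_2^2\le C\m$. The product $U_\ell(x_1\xi,t)W(x',t)$ is annihilated by $\frac\Lambda{4\pi}P-A_\ell$. When this operator is applied to $w_\ell$, the term with a derivative of $\zeta$ has norm at most $C(\Lambda/T)\m^{1/2}$. The terms with derivatives of $\chi$ have norm at most $C'\rho^{-1}\m^{1/2}$, with $C'$ independent of $\rho$. This proves \eqref{eq quasi}.

Both \eqref{eq lower} and \eqref{eq W lower} hold on a subset of $[T/4,3T/4]$ of measure at least $T/10$. By \eqref{eq physical} and Fatou's lemma, for large $\rho$,
$$
V(\{\|(\tilde w_\ell)\|_*>c\})\ge c\,T\rho\,\sqrt J\,\|f\|_2^2\cdot e^{-(n-1)t}p(t)\mu(t)=c\sqrt J\,\m\,,
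$$
since the last product is the constant $\mu_0$.

To prove the second estimate in \eqref{eq weak}, let $U^\flat$ be the truncation of $U$ at height $\eta p^{-1/2}$ at regular times, and zero at other times. Let $W^\flat$ be the truncation of $W$ at height $J^5\mu^{-1/2}$. If we replace $UW$ by $U^\flat W^\flat$ in the formula for $\tilde w$, we obtain by \eqref{eq physical} a function bounded by $\eta J^5=1/J$. We estimate the squared $L^2(V)$ norm of the change.
\begin{itemize}
\item The times in the support of $\beta(t/\Lambda)$ that are not regular contribute at most $C\varepsilon\m$.
\item At regular times, $(U-U^\flat)W$ contributes at most $CJ^{-9}\m$ by \eqref{eq upper}.
\item The term $U^\flat(W-W^\flat)$ contributes at most $CJ^{-10}\m$, by Proposition \ref{prop amplitude} and $\|W-W^\flat\|_2^2\le J^{-10}\mu\|W\|_4^4$.
\end{itemize}
This proves \eqref{eq weak}.

\subsection{The case $n=2$}
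We use the same definitions of $w_\ell$ and $\m$, without the factors $W$ and $\mu_0$. The proof of \eqref{eq quasi} is unchanged. By \eqref{eq lower}, at regular times
$$
\int\|(U_\ell)\|_*^2\,d\theta\ge c\sqrt J\,\|f\|_2^2\,.
$$
Integration in $t$ gives \eqref{eq strong}. \qed

\section{Divergence: Proof of Theorems \ref{thm main} and \ref{thm surface}}\label{sec divergence}

Let $\Lambda,\m,w_\ell,w$ be given by Proposition \ref{prop quasimodes}. For large $\lambda$ put
$$
v_\ell=\iota_\lambda w_\ell\,,\qquad F=\iota_\lambda w\,,\qquad\m_\lambda=(2\lambda/\pi)^{-(n-1)/2}\m\,.
$$
These functions are supported in a tube $\{|x|\le C'\lambda^{-1/2},\,|t|\le C'\}$, with $C'$ independent of $\lambda$. On $M$ consider the self-adjoint operator
$$
\mathcal H=\frac\Lambda{4\pi\lambda}\Big(-\Delta-\frac{(n-1)^2}4-\lambda^2\Big)\,.
$$
Divide $(-1/2,1/2]$ at the midpoints between consecutive numbers $A_\ell$ into half-open intervals. Let $\Pi_\ell$ be the spectral projection of $\mathcal H$ for the interval containing $A_\ell$, and define
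$$
\mathcal Sh(z)=\|(\Pi_\ell h(z))\|_*\,.
$$
For each $z$ this is a seminorm in $h$, and $\mathcal Sh\le2S^*h$. The Rademacher--Menshov inequality for $N$ orthogonal functions gives
\begin{equation}\label{eq RM}
\|\mathcal Sh\|_2\le C\log N\,\|h\|_2\le CJ\log J\,\|h\|_2\,.
\end{equation}

\subsection{A single tube}
Let $n\ge3$. Call $g$ admissible if $\pi_g$ is injective on the tube. A covering map that is injective on a compact set is injective on a neighborhood of it. So by Lemma \ref{lem cover}, $g$ is admissible with probability at least $1-1/J$ if $\lambda$ is large.

Let $g$ be admissible and put $h_{\ell,\nu}=(\iota_\lambda(e(\nu t/\Lambda)w_\ell))^g$ for $\nu\in\Z$. Then $F^g=\sum_{\ell,\nu}\hat\beta(\nu)h_{\ell,\nu}$. By \eqref{eq conj} and \eqref{eq quasi},
\begin{equation}\label{eq approx eigen}
\|(\mathcal H-A_\ell-\nu)h_{\ell,\nu}\|_2\le\big(CN^{-7}+C'(1+\nu^2)\lambda^{-1}\big)\m_\lambda^{1/2}\,.
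\end{equation}
Each number $A_\ell+\nu$ has distance at least $N^{-4}/8$ from the endpoints of our intervals. It lies in $(-1/2,1/2]$ only if $\nu=0$. By the spectral theorem and the smoothness of $\beta$, for large $\lambda$,
\begin{equation}\label{eq projections}
\sum_\ell\|\Pi_\ell F^g-\hat\beta(0)v_\ell^g\|_2\le CN^2\cdot N^4\cdot N^{-7}\m_\lambda^{1/2}=CN^{-1}\m_\lambda^{1/2}\,.
\end{equation}

By \eqref{eq weak}, the set $E=\{\|(v_\ell)\|_*>c\}\subset\Hy^n$ has volume $|E|\ge c\sqrt J\,\m_\lambda$. By \eqref{eq projections} and Chebyshev's inequality, we have $\mathcal SF^g\ge c$ on a set $E_g\subset\pi_g(E)$ of measure at least $(1-1/J)|E|$. If $g$ is not admissible, we put $E_g=\emptyset$ and replace all functions $h^g$ by zero.

By Lemma \ref{lem cover}, $\mathbb P(z\in E_g)\le|E|/|M|$ for every $z$. The integral of this probability over $M$ is at least $(1-2/J)|E|$. Therefore, for all $z$ outside a set of measure $4|M|/J$,
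\begin{equation}\label{eq hit}
\mathbb P(z\in E_g)\ge\frac{|E|}{2|M|}\,.
\end{equation}

\subsection{Random superposition}
Let $K=\lceil|M||E|^{-1}\log J\rceil$. Since $|E|\le|M|$, we have $K\m_\lambda\le CJ^{-1/2}\log J$. Choose $g_1,\dots,g_K\in\Gamma\backslash G$ and $a_1,\dots,a_K\in[-1,1]$ independently and uniformly, and let
$$
h=\sum_{i=1}^Ka_iF^{g_i}\,.
$$
If $z$ satisfies \eqref{eq hit}, then with probability at least $1-J^{-1/2}$ it lies in some $E_{g_i}$. In that case, fix all random variables except $a_i$. Since $\mathcal S$ is a seminorm, the values of $a_i$ with $\mathcal Sh(z)<2J^{-1/16}$ form a set of diameter at most $CJ^{-1/16}$. Hence
\begin{equation}\label{eq mostly large}
\E\,|\{\mathcal Sh<2J^{-1/16}\}|\le CJ^{-1/16}\,.
\end{equation}

Let $F_1$ be the truncation of $F$ at height $1/J$ and $F_2=F-F_1$. Split $h=h_1+h_2$ accordingly. By \eqref{eq weak},
$$
\E\|h_2\|_2^2\le K\|F_2\|_2^2\le CJ^{-9}\,.
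$$
For each $z$, the value $h_1(z)$ is a sum of independent centered variables bounded by $1/J$. By Lemma \ref{lem cover} its variance is at most $CJ^{-1/2}\log J$. Bernstein's inequality gives, for large $J$,
$$
\mathbb P(|h_1(z)|>u)\le4\exp(-uJ^{1/4})\,,\qquad u\ge J^{-1/8}\,.
$$
It follows that
\begin{equation}\label{eq mostly bounded}
\E\,\ex_{J^{-1/8}}(h)^2\le CJ^{-9}\,.
\end{equation}

Fix a realization for which \eqref{eq mostly large} and \eqref{eq mostly bounded} both hold without the expectations, with larger constants. Let $h^\flat$ be the truncation of $h$ at height $J^{-1/8}$. It is continuous, since $h$ is. By \eqref{eq RM},
$$
\|\mathcal S(h-h^\flat)\|_2\le CJ^{-3}\,.
$$
So $\mathcal Sh^\flat\ge J^{-1/16}$ outside a set of measure $CJ^{-1/16}$. The continuous function $f_J=J^{1/8}h^\flat$ thus satisfies
\begin{equation}\label{eq block}
\|f_J\|_\infty\le1\,,\qquad|\{S^*f_J<J^{1/16}/2\}|\le CJ^{-1/16}\,.
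\end{equation}

\begin{proof}[Proof of Theorem \ref{thm main}]
For $k\ge1$ let
$$
\mathcal U_k=\{f\in C(M):|\{S^*f>k\}|>|M|-1/k\}\,.
$$
This set is open, because membership is witnessed by finitely many $S_R$, and each $S_R$ is bounded on $C(M)$. Finite sums of eigenfunctions are dense in $C(M)$. If $f$ is such a sum and $\varepsilon>0$, then $S^*f$ is bounded, so by \eqref{eq block} we have $f+\varepsilon f_J\in\mathcal U_k$ for large $J$. Hence $\mathcal U_k$ is dense. By Baire's theorem $\bigcap_k\mathcal U_k$ is residual, and its elements satisfy $S^*f=\infty$ almost everywhere. For $R$ in a bounded range there are only finitely many functions $S_Rf$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm surface}]
Choose $g$ such that the axis projects to a geodesic that is not closed. Every nontrivial deck transformation of $\pi_g$ then moves the axis to a different geodesic, which meets it in at most one point. Only finitely many deck transformations are relevant for the tube. So the multiplicity of $\pi_g$ on the tube is bounded independently of $\lambda$, and the projected segment meets itself at only finitely many times $t$.

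Given any neighborhood of these times, for large $\lambda$ no point of the tube with $t$ outside the neighborhood shares its image with another point of the tube. Therefore, for each fixed bounded compactly supported function $u$, with values in a finite dimensional normed space,
$$
\|(\iota_\lambda u)^g\|_2^2=(2\lambda/\pi)^{-1/2}\big(\|u\|_2^2+o(1)\big)\qquad\text{as }\lambda\to\infty\,.
$$
We apply this to $|(\frac\Lambda{4\pi}P-A_\ell)w_\ell|$, and use the bounded multiplicity for the terms involving $\partial_t^2$. This gives \eqref{eq approx eigen}, and hence \eqref{eq projections}. Applying it to $w$ and to the vector $(w_\ell)$, we conclude from \eqref{eq quasi}, \eqref{eq strong} and \eqref{eq projections} that
$$
\|F^g\|_2^2\le C\m_\lambda\,,\qquad4\|S^*F^g\|_2^2\ge\|\mathcal SF^g\|_2^2\ge c\sqrt J\,\m_\lambda\,.
$$
Since $J$ is arbitrarily large, $S^*$ is not bounded on $L^2(M)$.
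\end{proof}

\end{document}
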